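\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bz}{\mathbf{z}}

\title{Solving Random Planted CSPs Is No Harder than Detecting Them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

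\begin{abstract}
We give a search-to-decision reduction for random planted Boolean constraint satisfaction problems that loses almost nothing in the number of constraints. It applies to every fixed planting distribution, to noisy $k$-XOR (sparse LPN), and to Goldreich's function. Let $r$ be the distribution complexity and let $n^{1+c}\le m\le n^{r/2-c}$. Given any algorithm that distinguishes planted from random instances with $m$ constraints, we recover the planted assignment from $m\cdot n^{\gamma}$ constraints with polynomial overhead in time, for every constant $\gamma>0$. With quasipolynomial overhead, $O(m)$ constraints suffice. Earlier reductions lost a fixed power of $n$, and those with inverse-polynomial success probability lost a factor of at least $n$.

The distinguisher needs only an inverse-polynomial advantage on expanding hypergraphs. It follows that every refutation algorithm yields a search algorithm at the same density. It also follows that if Goldreich's function is one-way with $n^{\beta}$ outputs, then on a random expander it is pseudorandom, with negligible advantage, with $n^{\alpha}$ outputs for every $1<\alpha<\min\{\beta,r/2\}$. Our reduction uses one pool of constraints for all of its calls to the distinguisher. We show that the resulting errors either can be computed and subtracted, or else reveal the planted assignment.
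\end{abstract}

\tableofcontents

\section{Introduction}

Random constraint satisfaction problems (CSPs) are among the main sources of average-case hardness in complexity theory and cryptography. Three tasks are associated with them. In \emph{search}, we see $m$ random $k$-ary constraints generated from a hidden assignment $x^*\in\pmo^n$, and must find $x^*$. In \emph{refutation}, we must certify that a fully random instance is unsatisfiable. In \emph{detection}, we need only tell the two kinds of instances apart. An algorithm for either of the first two tasks also solves the third.

The known algorithms for all three tasks lie on one curve. Raghavendra, Rao and Schramm~\cite{RRS17} showed that $\tilde O(n)\cdot(n/t)^{k/2-1}$ constraints can be refuted in time $n^{O(t)}$. For search, the polynomial-time end of this curve is due to Feldman, Perkins and Vempala~\cite{FPV15}. Basu, Hsieh, Lin and Manohar~\cite{BHLM25} obtained the whole curve, eight years after~\cite{RRS17}. The logarithmic factor was then removed by Mao~\cite{Mao26} for small $t$, and by Schmidhuber and Hastings~\cite{SH26} for $t$ up to $n^{1-\Omega(1)}$. Each of these works analyzes a particular algorithm. They leave open whether the agreement is necessary: if someone found a better detection or refutation algorithm, would search improve with it?

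Cryptography asks the same question. For Goldreich's function~\cite{Gol00} and for sparse learning parity with noise (LPN)~\cite{Ale03}, hardness of search is one-wayness, while most applications need hardness of detection, which is pseudorandomness. A line of work beginning with Applebaum~\cite{App13} reduces search to detection, but every such reduction multiplies the number of constraints by a fixed power of $n$ (Table~\ref{tab}). This is a large loss, since the whole range of interest is $n\ll m\ll n^{k/2}$. For $k\le4$, a factor of $n$ covers the entire range. For larger $k$, it costs a power of $n$ in the \emph{exponent} of the running time on the curve above.

\begin{table}[ht]
\centering\small
\begin{tabular}{lllll}
\toprule
 & Model & Constraints for search & Success & Overhead\\
\midrule
\cite{App13} & sensitive predicates & $O(m^3/\delta^2)$ & $\Omega(\delta)$ & $\poly(n)$\\
\cite{BSV19} & noisy XOR & $O(m(m/\delta)^{2/k})$ & $e^{-\tilde O((m/\delta)^{6/k})}$ & $\poly(n)$\\
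\cite{BRT25} & noisy XOR, search at arity $k+1$ & about $nm$ (constant $\delta$) & & $\poly(n)$\\
\cite{TV25} & all predicates & $\tilde O(mn^2/\delta^2)$ & $\Omega(\delta)$ & $\poly(n)$\\
\midrule
Theorem~\ref{thm:main} & all channels & $mn^\gamma$, any $\gamma>0$ & $1-o(1)$ & $\poly(n)$\\
Theorem~\ref{thm:main} & all channels & $O(m)$ & $1-o(1)$ & $n^{O(\log n)}$\\
\bottomrule
\end{tabular}
\caption{Search algorithms obtained from a distinguisher with $m$ constraints and advantage $\delta\ge1/\poly(n)$. In the last two rows the advantage is measured on expanders (Definition~\ref{def:adv}).}
\label{tab}
\end{table}

\subsection{Our results}

We show that search and detection need the same number of constraints, up to a factor $n^{\gamma}$ for arbitrarily small $\gamma$, whatever algorithm is used. If quasipolynomial time is allowed, the factor is a constant. We begin with a model that contains all of the problems above.

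\begin{definition}[Planted and null instances]
A \emph{channel} $W$ assigns to each $a\in\pmo^k$ a distribution $W(\cdot\mid a)$ on a finite set $Y$ of labels. Let $W_0(y)=\E_a W(y\mid a)$ for uniform $a$. We assume $W_0(y)>0$ for all $y$. A \emph{sample}, or constraint, is a pair $(C,y)\in Z:=[n]^k\times Y$, and $C$ is its \emph{scope}. For $x\in\pmo^n$ let $x_C=(x_{C_1},\dots,x_{C_k})$, and define
\[
P_x(C,y)=n^{-k}\,W(y\mid x_C),\qquad P_0(C,y)=n^{-k}\,W_0(y).
\]
A \emph{planted instance} consists of $m$ independent samples from $P_{x}$, for a uniformly random $x$. A \emph{null instance} consists of $m$ independent samples from $P_0$.
\end{definition}

\begin{definition}[Complexity]
For $S\subseteq[k]$ let $\widehat W_S(y)=\E_a[W(y\mid a)\prod_{j\in S}a_j]$. The \emph{complexity} $r$ of $W$ is the smallest size of a nonempty $S$ with $\widehat W_S\not\equiv0$.
\end{definition}

A random planted CSP with planting distribution $\mathcal Q$~\cite{FPV15,BHLM25} is the channel $W(y\mid a)=\mathcal Q(y\odot a)$, where $y\in\pmo^k$ lists the literal negations and $\odot$ is the entrywise product. Then $r$ is the distribution complexity of~\cite{FPV15}, and a null instance is a fully random CSP. Goldreich's function with predicate $P$ is the channel $y=P(a)$. Noisy $k$-XOR outputs $\prod_j a_j$ and flips it with some probability below $1/2$; here $r=k$. These problems can be solved in polynomial time from $\tilde O(n^{r/2}+n)$ samples~\cite{FPV15}, so we take $r\ge3$ and $n<m<n^{r/2}$.

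Some small advantages are useless for search. For example, with inverse-polynomial probability two XOR constraints have the same scope, and comparing their labels says nothing about $x^*$. We discount such accidents by measuring advantage on expanding instances only. Put
\[
g=\min\{m/n,\ n^{r/2}/m\},\qquad \rho=g^{1/(20k)} .
\]

\begin{definition}[Cores and advantage on expanders]\label{def:adv}
In a list of scopes, a position is \emph{shared} if its variable also occupies another position, in the same scope or in a different one. A nonempty list is a \emph{core} if each of its scopes has at least $r$ shared positions. An instance is \emph{expanding} if no sublist of at most $\rho$ of its scopes is a core. The \emph{advantage on expanders} of a test $A$ is
\[
\Bigl|\Pr_{\text{planted}}[A\text{ accepts and the instance is expanding}]-\Pr_{\text{null}}[A\text{ accepts and the instance is expanding}]\Bigr| .
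\]
\end{definition}

In the ranges below, an instance is expanding with probability $1-O(m/n^{r/2})$ (Lemma~\ref{lem:count}). So the advantage on expanders is within $O(m/n^{r/2})=o(1)$ of the ordinary advantage.

Call $x^*$ \emph{balanced} if $|\sum_i x_i^*|\le2\sqrt{n\log n}$. All but a $2/n^2$ fraction of assignments are balanced. Our main theorem is the following. Each oracle call is counted as one step.

\begin{mtheorem}[Search reduces to detection]\label{thm:main}
Fix a channel of complexity $r\ge3$ and constants $a,c>0$. Let $n$ be large and $n^{1+c}\le m\le n^{r/2-c}$. Suppose that a test $A$ on $m$ samples has advantage at least $n^{-a}$ on expanders. Then, with oracle access to $A$, one can output $x^*$ or $-x^*$ with probability at least $1-1/n$, for every balanced $x^*$,
\begin{enumerate}[(1)]
\item in time $\poly(n)$, from $m\cdot n^{\gamma}$ samples of $P_{x^*}$, for any constant $\gamma>0$;
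\item in time $n^{O(\log n)}$, from $O(m)$ samples of $P_{x^*}$.
\end{enumerate}
\end{mtheorem}

The search problem has the same channel and the same number of variables as the detection problem. The test is used as a black box, so it may be randomized, non-uniform or quantum. The converse reduction is easy: run the search algorithm and check its answer on $n$ further samples, using the score in Section~\ref{sec:round}. Thus, within $(1,r/2)$, search and detection have the same threshold exponent of $m$, for every class of running times that is closed under multiplication by polynomials.

\paragraph{Search from refutation.}
For planted CSPs and noisy XOR, balance is no restriction. We may multiply $x^*$ by a known random sign vector by adjusting the labels. Moreover, a refutation algorithm never declares a planted CSP unsatisfiable, so it is a distinguisher. This gives the following.

\begin{corollary}\label{cor:refute}
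Let $\mathcal Q$ be a fixed planting distribution of complexity $r\ge3$ that is supported on the satisfying assignments of a predicate $P$. Let $n^{1+c}\le m\le n^{r/2-c}$. Suppose that some algorithm running in time $T$ refutes at least half of the random $P$-instances with $m$ constraints. Then every planted assignment can be found, up to sign and with probability $1-o(1)$, from $O(m)$ constraints in time $n^{O(\log n)}T$, and from $mn^\gamma$ constraints in time $\poly(n)T$.
\end{corollary}

In the same way, a strong refutation algorithm for $r$-XOR is a distinguisher for every planted CSP of complexity $r$. For fixed $\mathcal Q$ and $n^{\Omega(1)}\le t\le n^{1-\Omega(1)}$, the search trade-offs of~\cite{BHLM25,SH26} therefore follow from the corresponding refutation trade-offs, and any improvement to the latter will carry over.

\paragraph{Goldreich's generator and sparse LPN.}
The number of samples in Theorem~\ref{thm:main}(1) does not depend on $a$. Only the running time does. Taking the contrapositive for each $a$ gives a conclusion with negligible advantage.

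\begin{corollary}\label{cor:prg}
Fix a channel of complexity $r\ge3$ and constants $1<\alpha<\beta$ with $\alpha<r/2$. Suppose that every polynomial-time algorithm, given a planted instance with $n^{\beta}$ samples, fails to find $\pm x^*$ with probability more than $2/n$ for all large $n$. Then planted and null instances with $n^{\alpha}$ samples, conditioned on being expanding, cannot be distinguished in polynomial time with non-negligible advantage.
\end{corollary}

In particular, weak one-wayness of Goldreich's function on a random hypergraph implies that the same function is pseudorandom on a random expander, at essentially the same stretch. Earlier routes to negligible advantage either change the function and increase its locality~\cite{AK19}, or assume one-wayness on all expanders~\cite{AR16}. In Corollary~\ref{cor:prg} the hypergraph is public and random, so the adversary has no advice that depends on it.

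\paragraph{The general trade-off.}
Theorem~\ref{thm:main} gives two points of a trade-off between time and samples.

\begin{mtheorem}[General reduction]\label{thm:general}
Fix a channel of complexity $r\ge3$, and let $n$ be large. Let $\ell\ge1$ be an integer, let $\delta\in(0,1]$, and set $\kappa=(n^k/\delta)^{1/\ell}$. Suppose that
\begin{equation}\label{eq:hyp}
\rho\ge\max\{\kappa,\ \ell\log n\}.
\end{equation}
There is an algorithm running in time $n^{O(\ell)}$ with the following guarantee. Given oracle access to a test on $m$ samples with advantage at least $\delta$ on expanders, and given
\[
O\Bigl(\kappa^3\Bigl(1+\frac{\ell}{\log\rho}\Bigr)m\Bigr)
\]
samples from $P_{x^*}$ for a balanced $x^*$, it outputs $x^*$ or $-x^*$ with probability at least $1-1/n$.
\end{mtheorem}

For Theorem~\ref{thm:main}(1), take a constant $\ell$ with $(k+a)/\ell\le\min\{\gamma/4,\,c/(20k)\}$. For (2), take $\ell=\lceil\log n\rceil$. This second choice also works when $m$ is only a sufficiently large power of $\log n$ away from $n$ and from $n^{r/2}$, and it then uses $O(m\log n)$ samples. In the range of Theorem~\ref{thm:main}, taking $\ell=\lceil n^{\gamma}\rceil$ for small $\gamma$ handles advantage $e^{-n^\gamma}$ with $O(mn^\gamma)$ samples, which is the setting of subexponential security.

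The constants depend only on $k$, $|Y|$, and a lower bound on $\max_{|S|=r,\,y}|\widehat W_S(y)|$. Hence the channel, which the reduction knows, may vary with $n$. This covers sparse LPN with noise rate $n^{-\Omega(1)}$, where the known polynomial-time tests below $n^{k/2}$ use Gaussian elimination~\cite{Ban26}. We keep $k$ constant and draw scopes from $[n]^k$; the latter convention is that of~\cite{BSV19,BHLM25,TV25}. We do not know whether $O(m)$ samples and polynomial overhead can be achieved together.

\section{Proof Overview}

We describe the case of polynomial time, where $\ell$ is a large constant. Section~\ref{sec:old} explains where earlier reductions spend their samples, and Section~\ref{sec:new} explains how we avoid this.

\subsection{Independent votes: the earlier reductions}\label{sec:old}

A hybrid argument~\cite{Yao82} turns a distinguisher into a predictor $G$ that has inverse-polynomial correlation with a function of a few coordinates of $x^*$. The reductions of~\cite{App13,TV25} strengthen such a predictor by letting it vote on polynomially many independent instances. Each vote uses $m$ new samples.

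\paragraph{The barrier to reusing samples.}
Suppose that we instead draw one pool of $m/s$ samples, and average $G$ over random subsets of size about $m$. Expand $G$ in orthogonal polynomials of the samples, under the planted distribution with $x^*$ fixed. The signal is the term of degree $0$. Averaging multiplies the variance of the degree-$d$ term by $s^d$. For $s=n^{-\gamma}$, this removes all terms above some constant degree. The terms of low degree survive, and they can be much larger than the signal. For example, $G$ might react to the number of constraints that contain a given variable. All votes would then inherit the same error from the pool.

\subsection{Peeling off the low-degree terms: our approach}\label{sec:new}

\paragraph{A dichotomy.}
The coefficients of degree $d$ are expected $d$-th derivatives of $G$. We can measure a derivative by inserting $d$ constraints of our own choice into the instance. Its estimate from the pool is disturbed only by terms of degree \emph{greater} than $d$. We therefore work from high degrees to low degrees. At each degree there are two cases.
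\begin{enumerate}[(1)]
\item The coefficients hardly depend on $x^*$. Then we learn them by simulating instances with assignments of our own, subtract the corresponding polynomial from $G$, and move down one degree.
\item The coefficients depend noticeably on $x^*$. Since the higher degrees have been dealt with, we can measure this dependence with good relative accuracy.
\end{enumerate}
The first case cannot occur at every degree. Otherwise the signal in $G$ would be explained by a low-degree polynomial that does not involve $x^*$. On an expander, such a polynomial has no signal at all.

\paragraph{Finding a correlated vector.}
The second case gives a bounded test, which we call a \emph{probe}, whose mean varies noticeably with the assignment. By symmetry, this mean depends only on $O(\ell)$ special coordinates and on the Hamming weight. We fill most of the probe's variables in a fixed way, and fill the others with random variables of our instance. The response of the probe to these choices gives a vector correlated with $x^*$.

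\paragraph{Amplifying and rounding.}
The previous step succeeds only for an inverse-polynomial fraction of pools. We show that a slightly larger pool almost always contains many subsets that are within $O(\ell)$ edits of a successful one, and we try all such edits. Finally, a vote on fresh samples turns the correlated vector into $\pm x^*$, as in~\cite{BQ09,BHLM25}.

\paragraph{Related ideas.}
Nagda and Raghavendra~\cite{NR25} used a resampling operator that damps high degrees to show that, under the planted clique conjecture, efficient tests cannot beat low-degree polynomials. Our dichotomy is in the same spirit, although we expand under the planted distribution and conclude with a search algorithm. Other hardness amplification results for planted problems appear in~\cite{BR11,HS24,AGL26}. Our amplification step follows the tensorization proof of reverse hypercontractivity~\cite{MOS13}.

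\section{Preliminaries}

Logarithms are natural. For $u,v\in\R^n$ we use the normalized quantities $\ip{u,v}=\frac1n\sum_iu_iv_i$, $\|v\|=\ip{v,v}^{1/2}$ and $\bar v=\frac1n\sum_iv_i$. For a random variable, $\|\cdot\|_p$ is the $L^p$ norm. We ignore the exponentially small errors caused by finite-precision arithmetic and sampling.

From now on we assume the hypotheses of Theorem~\ref{thm:general}. Since $g^2\le n^{r/2-1}$, we have
\[
\ell\log n\le\rho\le n^{1/80},\qquad n\rho^{20k}\le m\le n^{k/2}.
\]
In particular $\rho$ and $g$ tend to infinity, and $4\ell\le\rho$. We fix the parameters
\begin{equation}\label{eq:params}
\theta=\kappa^{-2},\qquad s=\frac{\theta}{2+6\ell/\log\rho},\qquad M_0=\frac ms,\qquad \Lambda=C_0\sqrt{n\ell\log n},
\end{equation}
where $C_0\ge2$ is a constant chosen in Section~\ref{sec:peel}. Note that $M_0\le\poly(n)$ and $\Lambda=O(\sqrt{n\rho})$.

We use Hoeffding's inequality for sampling both with and without replacement~\cite{Hoe63}, and the following comparison between the two.

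\begin{fact}[{\cite[Theorem 4]{DF80}}]\label{fact:df}
Draw $L$ balls from an urn of $n$ balls of two colors. The distributions of the color sequence with and without replacement are at $\ell_1$ distance at most $4L/n$.
\end{fact}

\subsection{Cores}

A union of cores in a list of scopes is again a core, because shared positions stay shared. The next two lemmas are standard in lower bounds for CSPs (see, e.g.,~\cite{KMOW17}). We prove them in Appendix~\ref{app}.

\begin{lemma}\label{lem:indep}
Suppose that no sublist of $C^1,\dots,C^t$ is a core. Let $x$ be uniform and, given $x$, let $y_i\sim W(\cdot\mid x_{C^i})$ independently. Then $y_1,\dots,y_t$ are independent with distribution $W_0$.
\end{lemma}

\begin{lemma}\label{lem:count}
Consider $m$, or $1+\operatorname{Poisson}(m)$, independent uniform scopes. For $1\le j\le\rho$, the expected number of cores with $j$ scopes is at most $g^{-j/2}$. The scopes are expanding with probability $1-O(m/n^{r/2})$.
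\end{lemma}

\subsection{Background on Poisson samples}

For a measure $\mu$ on $Z$, let $\Poi(\mu)$ be the random multiset in which the elements $z\in Z$ have independent Poisson multiplicities with means $\mu(z)$. We always count sub-multisets with multiplicity. For a function $H$ of multisets, define
\[
\nabla_zH(\eta)=H(\eta+z)-H(\eta),\qquad \nabla_{\bz}=\nabla_{z_1}\cdots\nabla_{z_d}\quad\text{for }\bz=(z_1,\dots,z_d)\in Z^d .
\]
The \emph{$d$-th kernel} of $H$ is $h_d(\bz)=\E_{\eta\sim\Poi(\mu)}\nabla_{\bz}H(\eta)$. Thus $h_0=\E H$. The following is Parseval's identity in this setting.

\begin{fact}[{\cite[Theorem 1.1]{LP11}}]\label{fact:fock}
If $H,H'$ are square-integrable under $\Poi(\mu)$ and have kernels $h_d,h'_d$, then
\[
\E[HH']=\sum_{d\ge0}\frac1{d!}\sum_{\bz\in Z^d}\mu^{\otimes d}(\bz)\,h_d(\bz)h'_d(\bz).
\]
\end{fact}

For a symmetric function $q:Z^d\to\R$, let $\Pi_q(\eta)$ be the sum of $q$ over the $d$-element sub-multisets of $\eta$. Its kernels of order greater than $d$ vanish, and its $d$-th kernel is $q$. For $j<d$, its $j$-th kernel is
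\begin{equation}\label{eq:polykernel}
\bz\mapsto\frac1{(d-j)!}\sum_{\bz'\in Z^{d-j}}\mu^{\otimes(d-j)}(\bz')\,q(\bz,\bz').
\end{equation}
A \emph{polynomial of degree at most $D$} is a sum of such functions with $d\le D$.

An \emph{$s$-thinning} of a multiset keeps each element independently with probability $s$.

\begin{lemma}\label{lem:thin}
Let $\zeta\sim\Poi(\mu/s)$ and let $\eta$ be an $s$-thinning of $\zeta$, so that $\eta\sim\Poi(\mu)$. For square-integrable $H$,
\[
\Var\bigl(\E[H(\eta)\mid\zeta]\bigr)=\sum_{j\ge1}\frac{s^j}{j!}\sum_{\bz\in Z^j}\mu^{\otimes j}(\bz)\,h_j(\bz)^2 .
\]
\end{lemma}
\begin{proof}
An element added to $\zeta$ survives with probability $s$. So the derivative in direction $z$ of $\zeta\mapsto\E[H(\eta)\mid\zeta]$ is $s\,\E[\nabla_zH(\eta)\mid\zeta]$, and the $j$-th kernel of this function is $s^jh_j$. Apply Fact~\ref{fact:fock} with the measure $\mu/s$.
\end{proof}

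\section{From Detection to Search}

In this section we prove Theorem~\ref{thm:general} from four lemmas. The first turns the distinguisher into an object of the following kind.

\begin{definition}[Probe]
A \emph{probe} is a randomized procedure $B$ that maps multisets of samples to $[-1,1]$, together with a set $I\subseteq[n]$ of size at most $3k\ell$, such that $b(x):=\E_{\zeta\sim\Poi(M_0P_x)}B(\zeta)$ satisfies:
\begin{enumerate}[(1)]
\item $b$ is invariant under permutations of the coordinates outside $I$;
\item there are $x,x'\in\pmo^n$ with $|\sum_ix_i|,|\sum_ix'_i|\le\Lambda$ and $|b(x)-b(x')|\ge1/(104\rho)$.
\end{enumerate}
\end{definition}

\begin{lemma}[Constructing a probe]\label{lem:probe}
Using the oracle $A$ and no samples, one can compute in time $n^{O(\ell)}$ a list of pairs $(B,I)$ that contains a probe with probability $1-e^{-\Omega(n)}$. Each $B$ calls $A$ and runs in time $n^{O(\ell)}$ on inputs of polynomial size.
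\end{lemma}

Fix a balanced $x^*$. Call $v\in\R^n$ \emph{useful} if $\bar v=0$, $\|v\|\le2$ and $|\ip{v,x^*}|\ge\rho^{-5}$.

\begin{lemma}[Finding a correlated vector]\label{lem:vector}
There is a randomized algorithm that takes a pair $(B,I)$ from this list and a sequence of $M_1=\lceil2\cdot3^kM_0\rceil$ samples, and runs in time $n^{O(\ell)}$. If $(B,I)$ is a probe, then there is a set $\mathcal S\subseteq Z^{M_1}$ with $P_{x^*}^{\otimes M_1}(\mathcal S)\ge1/n$ such that, on each sequence in $\mathcal S$, the algorithm outputs a useful vector with probability at least $n^{-O(\ell)}$.
\end{lemma}

\begin{lemma}[Amplification]\label{lem:amplify}
Let $\pi$ be a distribution on $Z$, and let $\mathcal S\subseteq Z^{M}$ satisfy $\pi^{\otimes M}(\mathcal S)\ge1/n$. Draw $M$ blocks, each of $K=\lceil4n^{2/\ell}\rceil$ independent samples from $\pi$. With probability at least $1-n^{-2}$ over the blocks, the following holds. A sequence formed by choosing a uniformly random entry from each block is within Hamming distance $5\ell$ of $\mathcal S$ with probability at least $n^{-4}/2$.
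\end{lemma}

\begin{lemma}[Rounding]\label{lem:round}
Given a list of $n^{O(\ell)}$ vectors that contains a useful one, and $O(m)$ fresh samples from $P_{x^*}$, one can output $x^*$ or $-x^*$ in time $n^{O(\ell)}$ with probability $1-O(n^{-2})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general} from Lemmas~\ref{lem:probe}--\ref{lem:round}]
We use the following algorithm, where $C$ is a large constant.

\begin{algorithm}[Search from a distinguisher]\mbox{}
\begin{description}
\item[Input:] An oracle $A$, the parameters $m,\ell,\delta$, and samples from $P_{x^*}$.
\item[Output:] An assignment in $\pmo^n$.
\item[Operation:]\mbox{}
\begin{enumerate}[(1)]
\item Compute the list of pairs $(B,I)$ from Lemma~\ref{lem:probe}.
\item Draw $M_1$ blocks of $K$ samples. Form $n^5$ sequences independently, each by choosing a random entry from every block.
\item For every pair $(B,I)$, and every element of $Z^{M_1}$ within distance $5\ell$ of one of these sequences, run the algorithm of Lemma~\ref{lem:vector} $n^{C\ell}$ times.
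\item Apply Lemma~\ref{lem:round} to the list of all outputs.
\end{enumerate}
\end{description}
\end{algorithm}

Suppose that Step (1) produces a probe, and let $\mathcal S$ be its set from Lemma~\ref{lem:vector}. This set is independent of the blocks. By Lemma~\ref{lem:amplify}, with probability $1-n^{-2}-e^{-\Omega(n)}$ Step (3) tries an element of $\mathcal S$. It then finds a useful vector with probability $1-e^{-\Omega(n)}$, and Step (4) outputs $\pm x^*$ with probability $1-O(n^{-2})$. The total failure probability is below $1/n$.

A Hamming ball of radius $5\ell$ has at most $(M_1|Z|)^{5\ell}=n^{O(\ell)}$ elements, so the running time is $n^{O(\ell)}$. Since $K\le5\kappa$, the number of samples is $KM_1+O(m)=O(\kappa^3(1+\ell/\log\rho)m)$.
\end{proof}

\section{Constructing a Probe}

In this section we prove Lemma~\ref{lem:probe}. Unless we say otherwise, expectations refer to the following experiment. Draw $x$ uniformly and $z_0\sim P_0$ independently. Given these, draw $\eta\sim\Poi(mP_x)$ and, when a tuple of length $d$ is needed, $\bz\sim P_x^{\otimes d}$. Define
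\[
\chi=\frac{P_x(z_0)}{P_0(z_0)}-1,\qquad \Gamma=\mathbf 1[\text{the scopes of }\eta+z_0\text{ are expanding}].
\]
We have $|\chi|\le2^k$. For any function $F$ of $(\eta,z_0)$, the quantity $\E[F\chi]$ is the mean of $F$ with $z_0$ drawn from $P_x$, minus its mean with $z_0$ drawn from $P_0$.

\subsection{A weak predictor}

Let $G(\eta,z_0)\in[0,1]$ be the acceptance probability of the following procedure. Reject unless $|\eta|=m-1$. Otherwise, order $\eta$ at random and insert $z_0$ at a uniformly random place $i\in[m]$. Redraw the labels after place $i$ from $W_0$, rename the variables by a random permutation, and run $A$. The function $G$ is invariant under renaming the variables of $(\eta,z_0)$.

Let $a_i$ be the probability that $A$ accepts and the instance is expanding, when the first $i$ samples come from $P_x$ and the other $m-i$ come from $P_0$. Since $x$ is uniform, renaming does not affect $a_i$. Therefore
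\begin{equation}\label{eq:signal}
|\E[G\chi\Gamma]|=\Pr[|\eta|=m-1]\cdot\frac1m\Bigl|\sum_{i=1}^m(a_i-a_{i-1})\Bigr|\ge\frac{\delta}{e\,m^{3/2}}\ge\frac{\delta}{e\,n^{3k/4}} .
\end{equation}
Here we used $\Pr[|\eta|=m-1]=e^{-m}m^m/m!\ge1/(e\sqrt m)$.

\subsection{No public polynomial explains the predictor}

For a function $H(\eta,z_0)$, let $h_d^x(z_0;\cdot)$ be the $d$-th kernel of $H(\cdot,z_0)$ under $\Poi(mP_x)$. Define the \emph{weight} of $H$ at degree $d$ by
\[
w_d(H)=\frac{m^d}{d!}\,\E\bigl[h_d^x(z_0;\bz)^2\bigr].
\]
By Fact~\ref{fact:fock}, $\sum_dw_d(H)=\E H^2$. A \emph{public polynomial} is a function
\[
Q(\eta,z_0)=\sum_{d=0}^{2\ell}\Pi_{q_d(z_0;\cdot)}(\eta)
\]
whose coefficients $q_d$ do not depend on $x$.

\begin{lemma}\label{lem:nopoly}
For every public polynomial $Q$ there is $0\le d\le2\ell$ with $w_d(G-Q)>\theta^{2\ell-d}$.
\end{lemma}

The signal in~\eqref{eq:signal} involves $\Gamma$, which does not have low degree. We first approximate $\Gamma$ by truncated inclusion--exclusion.

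\begin{lemma}\label{lem:approx}
There is a function $R(\eta,z_0)$, of degree at most $\ell$ in $\eta$, with $\|R\|_2\le2$ and $\|R-\Gamma\|_2\le3g^{-\ell/8}$.
\end{lemma}
\begin{proof}
For a list $U$ of scopes, let $c(U)=\sum_{U'\subseteq U}(-1)^{|U\setminus U'|}\,\mathbf 1[U'\text{ contains no core}]$. Then $|c(U)|\le2^{|U|}$, and M\"obius inversion gives
\[
\sum_{U\subseteq V}c(U)=\mathbf 1[V\text{ contains no core}].
\]
If $U$ is nonempty and is not a core, then it is not a union of cores. So some element of $U$ lies in no core inside $U$. Adding or removing this element does not change the indicator, and hence $c(U)=0$. Define
\[
R=\sum_{U\subseteq\eta+z_0,\ |U|\le\ell}c(U).
\]

Let $\mathcal E$ be the event that $\eta+z_0$ has no core with size in $(\ell,\rho]$. By Lemma~\ref{lem:count}, $\Pr[\mathcal E^c]\le g^{-\ell/2}$. Let $V$ be the union of all cores of size at most $\ell$. On $\mathcal E$ we have $|V|\le\ell$. Indeed, adding these cores one at a time gives at each step a core of size at most $2\ell\le\rho$, and so of size at most $\ell$. Thus on $\mathcal E$,
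\[
R=\sum_{U\subseteq V}c(U)=\mathbf 1[V=\emptyset]=\Gamma .
\]

Next, expand $R^4$ and group the nonzero terms by the union of the four sublists. This union is either empty or a core of size $j\le4\ell$. Its terms contribute at most $(3^j)^4$ in absolute value, since $\sum_U2^{|U|}=3^j$ over its sublists. By Lemma~\ref{lem:count},
\[
\E R^4\le1+\sum_{j=1}^{4\ell}81^jg^{-j/2}\le2 .
\]
Finally, H\"older's inequality gives $\|R-\Gamma\|_2\le\|R-\Gamma\|_4\Pr[\mathcal E^c]^{1/4}\le3g^{-\ell/8}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nopoly}]
We first show that $\E[Q\chi\Gamma]=0$. Condition on all the scopes, which leaves $x$ uniform, and suppose that $\Gamma=1$. Each term of $Q$ involves at most $2\ell+1\le\rho$ samples, including $z_0$. By Lemma~\ref{lem:indep}, their labels are independent with distribution $W_0$, whether the label of $z_0$ is planted or null. So each term has zero correlation with $\chi$.

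Suppose that $H=G-Q$ has $w_d(H)\le\theta^{2\ell-d}$ for all $d\le2\ell$. For $d>2\ell$ we have $w_d(H)=w_d(G)$, and these weights sum to at most $1$. Hence $\E H^2\le2\ell+2$. For fixed $x$ and $z_0$, the function $\chi R$ has no kernels of order greater than $\ell$. By Fact~\ref{fact:fock} and Cauchy--Schwarz,
\begin{align*}
|\E[G\chi\Gamma]|=|\E[H\chi\Gamma]|
&\le\Bigl(\sum_{d\le\ell}w_d(H)\Bigr)^{1/2}\|\chi R\|_2+\|H\|_2\,\|\chi(\Gamma-R)\|_2\\
&=O\bigl(\sqrt\ell\,(\theta^{\ell/2}+g^{-\ell/8})\bigr).
\end{align*}
Now $\theta^{\ell/2}=\kappa^{-\ell}=\delta/n^k$, and $g^{1/8}\ge\rho\ge\kappa$ by~\eqref{eq:hyp}. So the right side is $O(\sqrt\ell\,\delta/n^k)$, which contradicts~\eqref{eq:signal}.
\end{proof}

\subsection{Peeling: proof of Lemma~\ref{lem:probe}}\label{sec:peel}

Let $\nu=\frac12(\theta/m)^{\ell}$. Then $\nu\ge n^{-O(\ell)}$, and
\begin{equation}\label{eq:nu}
\frac{m^d}{d!}\,\nu^2\le\frac{\theta^{2\ell}}4\qquad\text{for all }d\le2\ell .
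\end{equation}

\begin{algorithm}[Peeling]\mbox{}
\begin{description}
\item[Input:] The oracle $A$.
\item[Output:] Tables $q_{2\ell},\dots,q_0$, which define functions $H_{2\ell},\dots,H_{-1}$.
\item[Operation:] Set $H_{2\ell}=G$. For $d=2\ell,\dots,0$:
\begin{enumerate}[(1)]
\item Let $h_d^x$ be the $d$-th kernel of $H_d$, and let $p_d(z_0;\bz)=\E[h_d^x(z_0;\bz)\mid z_0,\bz]$. Set $p_d=0$ on tuples of probability zero.
\item By simulation, compute a table $q_d$ with $|q_d-p_d|\le\nu$ everywhere, which is invariant under renaming the variables and under reordering $\bz$.
\item Set $H_{d-1}(\eta,z_0)=H_d(\eta,z_0)-\Pi_{q_d(z_0;\cdot)}(\eta)$.
\end{enumerate}
\end{description}
\end{algorithm}

\paragraph{Implementation.}
We claim that $|h_d^x|$ and $|q_d|$ are at most $N_d:=4^{\ell+1}(3m)^{2\ell-d}\le n^{O(\ell)}$. By~\eqref{eq:polykernel} and downward induction, both are at most
\[
2^d+1+\sum_{j=d+1}^{2\ell}m^{j-d}N_j\le 2^{2\ell+1}+N_d/2\le N_d .
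\]

We obtain an unbiased estimate of $\nabla_{\bz}H_d(\eta,z_0)$ by expanding the derivative into $2^d$ terms, running the predictor once for each value of $G$, and evaluating the polynomials exactly. Both the magnitude and the cost of this estimate are at most $n^{O(\ell)}(|\eta|+2\ell)^{2\ell}$. In particular, its second moment for $\eta\sim\Poi(mP_x)$ is $n^{O(\ell)}$, for all $x,z_0,\bz$.

We can sample $x$ conditioned on $\bz$ by enumerating the values of the at most $kd$ variables in $\bz$; the other coordinates are uniform. We can then sample $\eta$ ourselves. A median of means with $n^{O(\ell)}$ trials estimates an entry of $p_d$ to within $\nu$ with probability $1-e^{-\Omega(n)}$. We abort if some simulated $\eta$ has more than $2m$ elements, which also has probability $e^{-\Omega(n)}$.

By induction $H_d$ is invariant under renaming, so $p_d$ has both invariances in Step (2). We give them to $q_d$ by using one estimate for each orbit. Orbits are recognized by comparing labels and equality patterns under the $d!$ orderings. There are $n^{O(\ell)}=e^{o(n)}$ entries in all, so every estimate is accurate with probability $1-e^{-\Omega(n)}$. We assume this and regard the tables as fixed.

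\paragraph{The critical degree.}
Write $H_{-1}=G-Q$, where $Q$ is a public polynomial. By Lemma~\ref{lem:nopoly}, there is a largest $d\le2\ell$ with $w_d(H_{-1})>\theta^{2\ell-d}$. Fix this $d$. From now on, $h_j^x$ denotes the $j$-th kernel of $H_d$.

The difference $H_d-H_{-1}$ has degree at most $d$, and its $d$-th kernel is $q_d$. This has two consequences. First,
\begin{equation}\label{eq:above}
w_j(H_d)=w_j(H_{-1})\le\theta^{2\ell-j}\qquad\text{for all }j>d,
\end{equation}
where for $j>2\ell$ we use $w_j(G)\le1$. Second, the $d$-th kernel of $H_{-1}$ is $h_d^x-q_d$. Let $V=\E(h_d^x-p_d)^2$. Since $p_d$ is a conditional mean, $\E(h_d^x-q_d)^2\le V+\nu^2$. Together with~\eqref{eq:nu}, this gives
\begin{equation}\label{eq:V}
\frac{m^d}{d!}\,V\ge\frac34\,\theta^{2\ell-d},\qquad V\ge\nu^2 .
\end{equation}

\paragraph{Measuring the kernel from one pool.}
For given $z_0$ and $\bz\in Z^d$, let $T(\zeta)$ be the average of $n^{C\ell}$ unbiased estimates of $\nabla_{\bz}H_d(\eta,z_0)$. Each estimate uses a new $s$-thinning $\eta$ of the same $\zeta$. For $\zeta\sim\Poi(M_0P_x)$, the mean of $T$ is $h_d^x(z_0;\bz)$. Let $\sigma_x^2(z_0;\bz)$ be its variance. For a large enough constant $C$, the expected variance of $T$ given $\zeta$ is at most $\nu^2$. Applying Lemma~\ref{lem:thin} to $\nabla_{\bz}H_d$, we get
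\[
\sigma_x^2(z_0;\bz)\le\nu^2+\sum_{j\ge1}\frac{(sm)^j}{j!}\,\E_{\bz'\sim P_x^{\otimes j}}\bigl[h^x_{d+j}(z_0;\bz,\bz')^2\bigr].
\]
Now average over $x,z_0,\bz$, and use~\eqref{eq:nu} and~\eqref{eq:above}:
\begin{align*}
\frac{m^d}{d!}\,\E\sigma_x^2
&\le\frac{\theta^{2\ell}}4+\sum_{j\ge1}\binom{d+j}{j}s^j\,w_{d+j}(H_d)\\
&\le\theta^{2\ell-d}\sum_{j\ge0}\binom{d+j}{j}\Bigl(\frac s\theta\Bigr)^j
=\theta^{2\ell-d}\Bigl(1-\frac s\theta\Bigr)^{-(d+1)} .
\end{align*}
By~\eqref{eq:params}, we have $s/\theta\le1/2$, and the last factor is at most $e^{6\ell s/\theta}\le\rho$. Comparing with~\eqref{eq:V} gives
\begin{equation}\label{eq:snr}
\E\sigma_x^2\le2\rho V .
\end{equation}

\paragraph{Two assignments that the measurement separates.}
Given $(z_0,\bz)$, let $x'$ be an independent copy of $x$ from its conditional distribution. Let $\Delta=|h_d^x(z_0;\bz)-h_d^{x'}(z_0;\bz)|$, so that $\E\Delta^2=2V$. Let $\mathcal F$ be the event that both $|\sum_ix_i|$ and $|\sum_ix'_i|$ are at most $\Lambda$. Both assignments are uniform, so $\Pr[\mathcal F^c]\le4n^{-C_0^2\ell/2}$. Since $\Delta\le2N_0$ and $V\ge\nu^2$, we can choose the constant $C_0$ so that $\E[\Delta^2\mathbf 1_{\mathcal F^c}]\le V/2$. By~\eqref{eq:snr},
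\[
\E[\Delta^2\mathbf 1_{\mathcal F}]\ge\frac{3V}2>\E\Bigl[\frac V2+\frac{\sigma_x^2+\sigma_{x'}^2}{8\rho}\Bigr].
\]
Hence some outcome $(z_0,\bz,x,x')$ lies in $\mathcal F$ and satisfies $\Delta\ge\nu/2$ and $\sigma_x^2+\sigma_{x'}^2\le8\rho\Delta^2$. Fix this outcome.

Let $t$ be a multiple of $\nu/2$ within $\Delta$ of $h_d^x(z_0;\bz)$. Let $\lambda\in[26\rho\Delta,52\rho\Delta]$ be an integer power of two. Define
\[
B(\zeta)=\clip\bigl((T(\zeta)-t)/\lambda\bigr),
\]
where $\clip$ maps a real number to the nearest point of $[-1,1]$. The second moments of $T-t$ under $x$ and under $x'$ sum to at most $8\rho\Delta^2+5\Delta^2\le13\rho\Delta^2$. Since $|u-\clip(u)|\le u^2$,
\[
|b(x)-b(x')|\ge\frac\Delta\lambda-\frac{13\rho\Delta^2}{\lambda^2}\ge\frac{\Delta}{2\lambda}\ge\frac1{104\rho}.
\]

Let $I$ be the set of variables in $z_0$ and $\bz$. It has at most $k(2\ell+1)\le3k\ell$ elements. Since $H_d$ is invariant under renaming, and so is the distribution of our estimates, $b$ is invariant under permutations outside $I$. Thus $(B,I)$ is a probe. We have $|t|\le3N_0$ and $\nu\le\lambda\le104\rho N_0$. So there are $n^{O(\ell)}$ possibilities for $(d,z_0,\bz,t,\lambda)$, and we list them all. \qed

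\section{From a Probe to the Planted Assignment}

We now prove the other three lemmas. Throughout, $x^*$ is fixed and balanced. Let $p$ be the fraction of its coordinates that equal $+1$, so $|p-\frac12|\le\sqrt{(\log n)/n}$.

\subsection{Finding a correlated vector: proof of Lemma~\ref{lem:vector}}

The probe may respond to a coordinate in $I$, or only to the Hamming weight. We first show that in both cases it correlates with the sum of some set of coordinates.

\begin{lemma}\label{lem:scale}
Let $(B,I)$ be a probe. There are a set $F\subseteq[n]$ of size $1\le L\le n/\rho^6$ and an assignment $u\in\pmo^{[n]\setminus F}$ with $|\sum_iu_i|=O(\Lambda)$ such that
\[
\Bigl|\Cov\Bigl(b(u,\xi),\sum_{i\in F}\xi_i\Bigr)\Bigr|\ge\Omega(\rho^{-4.5})\sqrt L ,
\]
where the entries of $\xi\in\pmo^F$ are independent and equal $+1$ with probability $p$. Moreover, $F$ is either a single element of $I$ or the first $L$ coordinates outside $I$.
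\end{lemma}
\begin{proof}
Let $\tau=1/(104\rho)$, and take $x,x'$ from the definition of a probe. Change the coordinates of $x$ in $I$ to those of $x'$, one at a time. Suppose that some step changes $b$ by at least $\tau/(2|I|)=\Omega(\rho^{-2})$. Then let $F$ be that coordinate, and let $u$ be the current values of the others. The covariance is $2p(1-p)$ times the change, up to sign, and we are done.

Otherwise, fix the coordinates in $I$ to their values in $x'$. Write $b(j)$ for the value of $b$ when exactly $j$ coordinates outside $I$ equal $+1$. There are $j_1,j_2$ within $\Lambda$ of $n/2$ such that $|b(j_1)-b(j_2)|\ge\tau/2$.

Let $L^*$ be the largest power of two that is at most $n/\rho^6$. Let $S_t$ denote a binomial variable with parameters $t$ and $p$. For $L=1,2,4,\dots,L^*$, define
\[
b_L(j)=\E\,b(j-\lfloor pL\rfloor+S_{L-1}).
\]
Then $b_1=b$. All arguments of $b$ used below are $n/2\pm o(n)$, so they are in range. Let $\omega$ be the maximum of $\sqrt L\,|b_L(j+1)-b_L(j)|$ over these $L$ and over $|j-n/2|\le3\Lambda$.

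We have $b_{2L}(j)=\E\,b_L(j+X)$, where $X=S_L-\lfloor2pL\rfloor+\lfloor pL\rfloor$ is within $1$ of $S_L-pL$. Thus $\E|X|\le2\sqrt L$, and $\Pr[|X|>2\Lambda]\le1/n$ by Hoeffding's inequality. It follows that
\[
|b_{2L}(j)-b_L(j)|\le2\omega+2/n\qquad\text{for }j\in\{j_1,j_2\}.
\]
At the largest scale, $|b_{L^*}(j_1)-b_{L^*}(j_2)|\le2\Lambda\omega/\sqrt{L^*}=O(\rho^{3.5})\,\omega$. Summing over the scales gives
\[
\tau/2\le O(\log n)(\omega+1/n)+O(\rho^{3.5})\,\omega ,
\]
and therefore $\omega=\Omega(\rho^{-4.5})$.

Take $L$ and $j$ that attain $\omega$, and let $F$ be the first $L$ coordinates outside $I$. Let $u$ agree with $x'$ on $I$ and have exactly $j-\lfloor pL\rfloor$ other entries equal to $+1$. Then $|\sum_iu_i|=O(\Lambda+|I|+|2p-1|L)=O(\Lambda)$. For each $i\in F$,
\[
\Cov(b(u,\xi),\xi_i)=2p(1-p)\,\bigl(b_L(j+1)-b_L(j)\bigr).
\]
Summing over $i\in F$ proves the lemma.
\end{proof}

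To run the probe on rearrangements of $x^*$, we make three copies of each variable. On the variable set $[n]\times[3]$, define $\tilde x(i,c)=x_i^*$. Attaching an independent uniform copy number to each position turns a sample from $P_{x^*}$ into a sample from $P_{\tilde x}$. Using a Poisson number of the input samples, we obtain $\tilde\zeta\sim\Poi(3^kM_0P_{\tilde x})$. The $M_1$ samples suffice except with probability $e^{-\Omega(n)}$, and otherwise we abort.

For an injection $\phi:[n]\to[n]\times[3]$, let $\zeta_\phi$ consist of the samples of $\tilde\zeta$ whose scopes lie in the image of $\phi$, renamed by $\phi^{-1}$. Then $\zeta_\phi\sim\Poi(M_0P_{\tilde x\circ\phi})$.

\begin{algorithm}[A correlated vector from a probe]\mbox{}
\begin{description}
\item[Input:] A pair $(B,I)$ and $M_1$ samples.
\item[Output:] A vector in $\R^n$.
\item[Operation:]\mbox{}
\begin{enumerate}[(1)]
\item Form $\tilde\zeta$. Guess the set $F$ of Lemma~\ref{lem:scale} among its at most $n$ possibilities, and let $L=|F|$.
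\item Choose a uniformly random injection $\phi_0:[n]\setminus F\to[n]\times\{1,2\}$.
\item Output the average of $n^4$ independent trials of the following. Choose a uniformly random injection $\psi:F\to[n]$. Extend $\phi_0$ to $\phi$ by setting $\phi(f)=(\psi(f),3)$ for $f\in F$. Run $B$ on $\zeta_\phi$, and form the vector with entries
\[
B(\zeta_\phi)\cdot\bigl(n\cdot\mathbf 1[i\in\psi(F)]-L\bigr)/\sqrt L,\qquad i\in[n].
\]
\end{enumerate}
\end{description}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:vector}]
Call $(F,\phi_0)$ \emph{lucky} if $F$ is correct, $\tilde x\circ\phi_0$ agrees with $u$ on $I\setminus F$, and the two have the same number $j$ of entries $+1$ outside $I$. This event is independent of the samples.

We claim that it has probability $n^{-O(\ell)}$. Given the correct $F$, agreement on $I\setminus F$ has probability at least $3^{-|I|}$. The remaining $n'=n-o(n)$ values are drawn without replacement from $N=2n-|I\setminus F|$ variables, of which $N_+=N/2\pm O(\Lambda)$ equal $+1$. Also $j=n'/2\pm O(\Lambda)$. By the bound $\binom{N}{N/2+t}\ge2^Ne^{-O(t^2/N)}/(N+1)$, the probability of drawing exactly $j$ entries $+1$ is
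\[
\binom{n'}{j}\binom{N-n'}{N_+-j}\Big/\binom{N}{N_+}\ge\frac{e^{-O(\Lambda^2/n)}}{\poly(n)}=n^{-O(\ell)} .
\]

Fix a lucky pair. Let $v$ be the expectation of one trial given $\tilde\zeta$. For every $w\in\R^n$,
\begin{equation}\label{eq:chow}
\ip{v,w}=\E\Bigl[B(\zeta_\phi)\cdot\frac1{\sqrt L}\sum_{f\in F}(w_{\psi(f)}-\bar w)\ \Big|\ \tilde\zeta\Bigr].
\end{equation}
The terms of the sum have mean zero, variance at most $\|w\|^2$, and nonpositive covariances. Since $|B|\le1$, we get $|\ip{v,w}|\le\|w\|$. Thus $\|v\|\le1$.

Now put $w=x^*$ in~\eqref{eq:chow} and average over $\tilde\zeta$. By the invariance of $b$,
\[
\E\ip{v,x^*}=\E[b(u,\xi)\,\Xi],\qquad \Xi=\frac1{\sqrt L}\sum_{f\in F}\bigl(\xi_f-(2p-1)\bigr),
\]
where $\xi$ is drawn from the entries of $x^*$ without replacement. If $\xi$ were drawn with replacement, this expectation would have magnitude $\Omega(\rho^{-4.5})$, by Lemma~\ref{lem:scale}. In both cases $|\Xi|\le2\sqrt n$, and $|\Xi|\le3\sqrt{\log n}$ except with probability $2n^{-4.5}$. By Fact~\ref{fact:df}, the two expectations differ by at most
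\[
12\sqrt{\log n}\cdot L/n+O(n^{-4})=O(\rho^{-5.5}).
\]
Hence $|\E\ip{v,x^*}|\ge4\rho^{-5}$ for large $n$. As $|\ip{v,x^*}|\le1$, we have $|\ip{v,x^*}|\ge2\rho^{-5}$ with probability at least $2\rho^{-5}$.

Each trial vector has coordinate sum zero and squared norm at most $n$. So the output has coordinate sum zero, and by Markov's inequality it is within $1/n$ of $v$ with probability at least $1-1/n$. Given a lucky pair, the output is therefore useful with probability at least $2\rho^{-5}-1/n-e^{-\Omega(n)}\ge2/n$. Let $\mathcal S$ be the set of input sequences on which the output is useful with probability at least $1/n$, conditioned on the pair being lucky. By averaging, $\mathcal S$ has probability at least $1/n$.
\end{proof}

\subsection{Amplification: proof of Lemma~\ref{lem:amplify}}

\begin{proof}
Let $\lambda=n^{-1/\ell}$, so that $K\ge4/\lambda^2$. Call a positive function $h$ on $Z^M$ \emph{smooth} if changing one coordinate changes $h$ by a factor of at most $1/\lambda$. Let $Jh$ be the average of $h$ over all ways of choosing one entry from each block. It is a function of the blocks. We claim that every smooth $h$ satisfies
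\begin{equation}\label{eq:reverse}
\E\bigl[1/Jh\bigr]\le\bigl(\E_{\pi^{\otimes M}}\sqrt h\bigr)^{-2}.
\end{equation}

For $M=1$, normalize so that $\E h=1$. Then $\lambda\le h\le1/\lambda$. The identity $1/t=2-t+(t-1)^2/t$ gives
\[
\E[1/Jh]\le1+\frac{\Var h}{K\lambda}\le1+\frac\lambda4\Var h .
\]
On the other hand, $|\sqrt t-\sqrt{t'}|\ge\frac{\sqrt\lambda}2|t-t'|$ for $0<t,t'\le1/\lambda$. So
\[
\bigl(\E\sqrt h\bigr)^2=1-\Var\sqrt h\le1-\frac\lambda4\Var h .
\]
The product of the two bounds is at most $1$, which proves~\eqref{eq:reverse} in this case.

For $M>1$ and $z\in Z$, let $\varphi_z=(Jh(z,\cdot))^{1/2}$, a function of blocks $2,\dots,M$. For fixed values of these blocks, $z\mapsto\varphi_z^2$ is smooth. So the case $M=1$ gives $\E[1/Jh]\le\E[(\E_{z\sim\pi}\varphi_z)^{-2}]$. The functional $\mathcal N(\varphi)=(\E\varphi^{-2})^{-1/2}$ is concave on positive functions, by the reverse Minkowski inequality. Using the induction hypothesis for each $h(z,\cdot)$,
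\[
\mathcal N(\E_z\varphi_z)\ge\E_z\,\mathcal N(\varphi_z)\ge\E\sqrt h .
\]
This proves~\eqref{eq:reverse}.

Apply it to $h=\lambda^{\operatorname{dist}(\cdot,\mathcal S)}$, which is smooth and has $\E\sqrt h\ge1/n$. By Markov's inequality, $Jh\ge n^{-4}$ with probability at least $1-n^{-2}$. Sequences at distance more than $5\ell$ from $\mathcal S$ contribute at most $\lambda^{5\ell}=n^{-5}$ to $Jh$. Since $h\le1$, the other sequences have probability at least $n^{-4}-n^{-5}\ge n^{-4}/2$.
\end{proof}

\subsection{Rounding: proof of Lemma~\ref{lem:round}}\label{sec:round}

\begin{proof}
Fix a set $S$ of size $r$ and a label $y^*$ with $c_W:=\widehat W_S(y^*)\ne0$. Fix $j_0\in S$. Let $f(y)=\mathbf 1[y=y^*]-W_0(y^*)$. For $(C,y)\sim P_{x^*}$,
\begin{equation}\label{eq:fourier}
\E[f(y)\mid C]=\sum_{|S'|\ge r}\widehat W_{S'}(y^*)\prod_{j\in S'}x^*_{C_j}.
\end{equation}

\emph{Rounding one vector.} Let $v$ be useful. For $i\in[n]$, define
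\[
X_i=n\cdot\mathbf 1[C_{j_0}=i]\cdot f(y)\prod_{j\in S\setminus\{j_0\}}v_{C_j}.
\]
The entries of $C$ are independent, so $\E X_i^2\le4^{r-1}n$. To compute $\E X_i$, use~\eqref{eq:fourier}. Since $\bar v=0$, only sets $S'\supseteq S\setminus\{j_0\}$ contribute. Each such set other than $S$ has a position outside $S$, which contributes a factor $2p-1=o(1)$. Therefore
\[
\E X_i=\ip{v,x^*}^{r-1}\bigl(c_Wx_i^*+o(1)\bigr).
\]
By Chebyshev's inequality, the average of $X_i$ over $O(n\rho^{10(r-1)})$ samples has the sign of $\E X_i$ with probability at least $3/4$. Take the majority of $O(\log n)$ such signs for each $i$. With probability at least $1-n^{-2}$, the result is $x^*$ or $-x^*$. This uses $O(n\rho^{10k})\le O(m)$ samples.

\emph{Choosing from the list.} Round every vector in the list, using one batch of samples. With probability at least $1-n^{-2}$, the resulting sign vectors include $x^*$ or $-x^*$. For each sign vector $w$, let $w^\circ=w-\bar w\mathbf 1$, and define its \emph{score} as
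\[
\E\Bigl[f(y)\prod_{j\in S}w^\circ_{C_j}\Bigr]=\ip{w^\circ,x^*}^r\,(c_W+o(1)).
\]
The quantity inside the expectation is bounded by $2^r$, and there are $n^{O(\ell)}$ candidates. By Hoeffding's inequality, a second batch of $n$ samples estimates all scores to within $o(1)$ with probability at least $1-n^{-2}$. The scores of $\pm x^*$ have magnitude $|c_W|-o(1)$. So the candidate $w$ whose estimate is largest in magnitude has $|\ip{w^\circ,x^*}|\ge1-o(1)$. In particular $w^\circ$ is useful, and rounding it with a third batch gives $x^*$ or $-x^*$.
\end{proof}

\appendix
\section{Proofs of Auxiliary Statements}\label{app}

\subsection{Proof of Lemma~\ref{lem:indep}}
\begin{proof}
The whole list is not a core, so some scope, say $C^t$, has fewer than $r$ shared positions. The variables in its other positions are distinct and occur nowhere else. Condition on all remaining variables and on $y_1,\dots,y_{t-1}$. The unshared variables of $C^t$ are still independent and uniform. In the expansion
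\[
W(y\mid a)=W_0(y)+\sum_{|S|\ge r}\widehat W_S(y)\prod_{j\in S}a_j ,
\]
every $S$ in the sum contains an unshared position, so its term averages to zero. Thus $y_t$ has conditional distribution $W_0$. The lemma follows by induction on $t$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:count}}
\begin{proof}
A core with $j$ scopes has at least $rj$ shared positions. When its $kj$ positions are read in order, at least $rj/2$ of them repeat an earlier variable. Given the earlier positions, each position does so with probability at most $kj/n$. So $j$ uniform scopes form a core with probability at most $2^{kj}(kj/n)^{rj/2}$. In both models, the expected number of sublists of size $j$ is at most $2(em/j)^j$. Hence the expected number of cores of size $j$ is at most
\[
\bigl(Cj^{r/2-1}\,m/n^{r/2}\bigr)^j
\]
for a constant $C$ that depends only on $k$. For $j\le\rho$, the base is at most $C\rho^{k/2}/g\le g^{-1/2}$, which gives the first claim. For the second, the sum over $j\le\rho$ is at most
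\[
\frac{Cm}{n^{r/2}}\sum_{j\ge1}j^{r/2-1}g^{-(j-1)/2}=O\bigl(m/n^{r/2}\bigr).\qedhere
\]
\end{proof}

\end{document}
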